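\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\BA}{\mathbf{A}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathscr{B}}
\newcommand{\CD}{\mathscr{D}}
\newcommand{\CN}{\mathscr{N}}
\newcommand{\CO}{\mathscr{O}}
\newcommand{\CR}{\mathscr{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\aess}{\alpha_{\operatorname{ess}}}
\DeclareMathOperator{\Ad}{Ad}
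\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Pic}{Pic}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Weak approximation for flag varieties]{Optimal quantitative weak approximation for flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the exact exponent of weak approximation for every generalised flag variety over every number field. Each adelic ball of radius $r$ contains a rational point of height $O(r^{-\delta-\eps})$, where $\delta$ is the least degree of a rational curve through two general points, and $\delta$ cannot be lowered. This gives the essential approximation constants of rational points at all places. For cominuscule varieties we also prove the Manin--Peyre formula in each adelic ball, off one hyperplane section, starting essentially at the height of the first point.
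\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $k$ be a number field, and let $X=G/P$ be a flag variety of dimension $n\geq1$. Thus $G$ is a connected semisimple $k$-group, not necessarily split, and $P$ is a parabolic $k$-subgroup. By work of Franke--Manin--Tschinkel \cite{FMT} and Peyre \cite{Peyre}, the rational points of $X$ equidistribute in the adelic space $X(\BA)$. The problem of quantitative weak approximation asks how large the height must be before they reach a given small open set.

For quadrics over $\BQ$ of dimension at least three, Huang, Schindler and Shute \cite{HSS1} found the optimal range by the delta method, improving on results of Browning--Loughran and Kelmer--Yu (see \cite[\S1.3]{HSS1}). In \cite{HSS2} they treat non-split quadric surfaces. There they reach the optimal exponent $2$ at the real place, but only the exponent $4$ at the finite places. For general flag varieties over $\BQ$, Huang and de Saxc\'e \cite{HdS} prove local equidistribution at the real place, around almost all points and around certain non-degenerate points.

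In this article we find the optimal exponent for all $X$ and all $k$, uniformly in the target and in the set of places.

\subsection{The exponent of weak approximation}
Fix a projective embedding of $X$, and for each place $v$ put
$$d_v(x,y):=\min\left(1,\frac{\max_{i,j}|x_iy_j-x_jy_i|_v}{\max_i|x_i|_v\max_j|y_j|_v}\right).$$
Let $S$ be a finite set of places containing the archimedean ones. For $v\in S$ take $\xi_v\in X(k_v)$ and $r_v\in|k_v^\times|_v$ with $r_v\leq1$, where $r_v<1$ if $v$ is finite. We call
$$\CB:=\{(x_v)\in X(\BA):d_v(x_v,\xi_v)\leq r_v\text{ for all }v\in S\}$$
an \emph{adelic ball of radius} $r:=\prod_{v\in S}r_v$. Over $\BQ$, a real ball of radius $1/R$ together with a congruence condition modulo $q$ has $r=1/(qR)$.

For every nef line bundle $L$ on $X$, fix a height $H_L$ relative to $k$. Let $\delta(L)$ be the least $L$-degree of a rational curve on $X_{\overline k}$ through two general points.

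\begin{theorem}\label{thm:main}
Let $\eps>0$ and let $Z\subset X$ be an effective divisor. Every adelic ball of radius $r$ contains a point $x\in X(k)\setminus Z$ such that, for all nef $L$,
$$H_L(x)\ll r^{-(1+\eps)\delta(L)}.$$
The implied constant depends only on $X$, $H_L$, $\eps$ and $\deg Z$. If it may also depend on $S$, then one can take $\eps=0$.
\end{theorem}

The exponent is sharp for every $X$ and at every place. For $\xi\in X(k_v)$, the \emph{essential approximation constant} $\aess^v(\xi,L)$ is the supremum of those $\alpha$ for which $H_L(x)d_v(x,\xi)^\alpha\gg1$ on the rational points of some dense Zariski open set (cf.\ \cite{MR} and \cite[Appendix A]{HSS1}).

\begin{theorem}\label{thm:sharp}
Let $L$ be ample and let $v$ be any place of $k$.
\begin{enumerate}
\item As $B\to\infty$, the set $\{x\in X(k):H_L(x)\leq B\}$ has covering radius $\asymp B^{-1/\delta(L)}$ in $X(k_v)$.
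\item We have $\aess^v(\xi,L)\leq\delta(L)$ for every $\xi\in X(k_v)$, with equality if $\xi\in X(k)$.
\end{enumerate}
\end{theorem}

\begin{remarks}\label{rmk:examples}\hfill
\begin{enumerate}
\item Proposition \ref{prop:delta} computes $\delta(L)$ from the root system. For varieties of $i$-planes in an $m$-dimensional space, with the Pl\"ucker height, one finds:
\begin{center}
\begin{tabular}{l|c}
$X$ & $\delta$\\ \hline
all $i$-planes & $\min(i,m-i)$\\
isotropic for a symplectic form & $i$\\
isotropic for a quadratic form, $2i<m$ & $2\lceil i/2\rceil$\\
isotropic for a quadratic form, $2i=m$ & $2\lfloor i/2\rfloor$
\end{tabular}
\end{center}
The fundamental weights of $E_8$ give $4,8,10,14,12,8,6,2$. For quadric surfaces we get $\delta=2$, which answers the question in \cite[Remark 1.3]{HSS2}.
\item For instance, for every $q$, every complete flag of free direct summands of $(\BZ/q\BZ)^m$ lifts to a flag of primitive sublattices $\Lambda_1\subset\dots\subset\Lambda_{m-1}\subset\BZ^m$ with
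$$\covol\Lambda_i\ll_{m,\eps}q^{\min(i,m-i)+\eps}.$$
This may be compared with the lifting theorem of Kamber and Varj\'u \cite{KV} for $\SL_m$.
\end{enumerate}
\end{remarks}

\subsection{Counting points in shrinking balls}
We call $X$ \emph{cominuscule} if $P$ is a maximal parabolic $k$-subgroup with abelian unipotent radical. This class contains all smooth quadrics with a rational point other than split surfaces, the ordinary and Lagrangian Grassmannians, the spinor varieties, and two exceptional varieties. It also contains their forms with a rational point and their Weil restrictions.

For such $X$ the Schubert divisor $D$ generates $\Pic X$, and we write $-K_X=\kappa D$. Choose sections $s_j$ spanning $H^0(X,-K_X)$ and put $H(x):=\prod_v\max_j|s_j(x)|_v$. Let $\tau$ be the associated Tamagawa measure \cite{Peyre} on $X(\BA)$.

\begin{theorem}\label{thm:count}
Let $X$ be cominuscule. There are $C,\sigma>0$ with the following property. For every adelic ball $\CB$ of radius $r$ there are a $G(k)$-translate $Z$ of $D$ and a number $B_0$ with
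$$r^{-n}\ll B_0\ll r^{-\delta(-K_X)},$$
such that $\CN(B):=\#\{x\in X(k)\cap\CB:x\notin Z,\ H(x)\leq B\}$ vanishes for $B<B_0$ and satisfies
$$\CN(B)=\frac{\tau(\CB)}{\kappa}\,B\left(1+O\left(C^{\#S}\left(\frac{B_0}{B}\right)^{\sigma}\right)\right)\qquad\text{for }B\geq B_0.$$
The implied constants do not depend on $\CB$.
\end{theorem}

\begin{remarks}\hfill
\begin{enumerate}
\item The main term is Peyre's prediction. Since $C^{\#S}\ll_\eps r^{-\eps}$, the range is essentially optimal for each individual ball, and not only in the worst case. A refinement sensitive to the Diophantine properties of the centre was suggested for quadrics in \cite[\S1.3]{HSS1}.
\item On a non-split quadric surface $Z$ has only one rational point, so it can be ignored. The condition $\tau>\frac12$ in the notation of \cite[Theorem 1.2]{HSS2} thus becomes $\tau>0$, and a real condition may be imposed at the same time.
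\item In general $Z$ must be removed. On $\operatorname{Gr}(2,5)$, a linear space $\BP^3$ through a rational centre has $\gg r^3B^4$ points of Pl\"ucker height at most $B$ in the real ball of radius $r$. This exceeds the expected total $r^6B^5$ for $r^{-2}\leq B=o(r^{-3})$.
\end{enumerate}
\end{remarks}

\subsection{Methods and further comments}
We use neither the circle method nor spectral theory. The translation of approximation on flag varieties into the language of lattices is well established; see \cite{FKMS,dS,HdS,Pfitscher}. A diagonal flow magnifies Carnot--Carath\'eodory balls. Unless the unipotent radical of $P$ is abelian, these are not the balls considered here.

We therefore construct the point of Theorem \ref{thm:main} in stages, one for each root of Kostant's cascade \cite{Kostant}. Each stage needs only one return of a unipotent orbit to a nearly bounded set, and leaves a nearly bounded lattice in the next Levi subgroup. For fixed $S$ the return is supplied by the non-divergence theorem of Margulis and Dani, in the form given by Kleinbock and Tomanov \cite{KT}. Its constants depend on the primes in $S$, so for general $S$ we use an interpolation argument instead (Lemma \ref{le:return}).

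The geometry in \S\ref{se:delta} is essentially known. The link between the cascade and minimal curves is in B\"arligea's work \cite{Barligea}, and the maximal order of vanishing of a section is the degree computed in \cite{BBDF}. We give a proof because we need the statement for relative root systems.

Theorem \ref{thm:count} rests on a count for twisted heights which is uniform in the twist. Counts of this type for Grassmannians, without local conditions, are due to Thunder \cite{Thunder} and Kim \cite{Kim}. Our local integrals are modelled on those of Chambert-Loir and Tschinkel \cite{CLT}. Unlike \cite{HSS1,HSS2}, we do not make the power saving explicit. Outside the cominuscule case we prove no asymptotic formula.

\subsection{Notation and conventions}
Absolute values are normalised as moduli of Haar measure, and $|t|:=\prod_v|t_v|_v$ for an idele $t$. For finite $v$ we write $\fo_v$, $\fp_v$ and $q_v$ for the ring of integers, its maximal ideal and the size of the residue field. Unless another norm is specified, $\|\cdot\|_v$ is the maximum norm of a vector, matrix or polynomial, and $\|\cdot\|:=\prod_v\|\cdot\|_v$.

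We write $a_v\ll_vb_v$ if $a_v\leq C_vb_v$ for a fixed family of constants with $C_v=1$ for almost all $v$. Such estimates can be multiplied over any set of places. All constants may depend on $X$ and on choices made once and for all. The value of $C$ may change from line to line.

\section{Set-up}
\subsection{Roots, heights and reduction theory}
We refer to \cite{BT} for the structure theory. Until \S\ref{se:count} we take $G$ simply connected, and we fix an embedding $G\subset\SL_N$. Let $P_0\subset P$ be a minimal parabolic $k$-subgroup, with unipotent radical $U_0$ and Lie algebra $\fp_0$. Let $A\subset P_0$ be a maximal split torus. Roots are taken relative to $A$, and those in $U_0$ are positive. Let $w_0\in G(k)$ represent the longest Weyl element.

Write $o$ for the base point of $X$, and $D$ for the complement of the open cell $U_0w_0o$. We have $X(k)=G(k)o$ and $X(k_v)=G(k_v)o$. By compactness, and by the theorems of Lang and Hensel at almost all places, every $\xi_v\in X(k_v)$ can be written as
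\begin{equation}\label{eq:bv}
\xi_v=b_vo,\qquad b_v\in G(k_v),\quad\|b_v\|_v\ll_v1.
\end{equation}

Let $L$ be nef. Then $V:=H^0(X,L)^*$ is an irreducible representation. The map $X\to\BP(V)$ sends $o$ to a line $ke$, on which $P$ acts by a character $\lambda$, and
\begin{equation}\label{eq:height}
H_L(\gamma o)\asymp\|\gamma e\|\qquad(\gamma\in G(k)).
\end{equation}
The lowest weight space of $V$ is spanned by $e':=w_0e$. Let $f\in H^0(X,L)$ be the linear form giving the coefficient of $e'$. It is $U_0$-invariant, so it has no zero outside $D$. Also $f(ay)=(w_0\lambda)(a)f(y)$ for $a\in A$.

Embed the identity component of $A(\BR)$ diagonally at the archimedean places. Let $A^-$ be the set of its elements $a$ with $\alpha(a)\leq1$ for all positive roots $\alpha$.

\begin{lemma}\label{le:reduction}
Let $G\subset\SL_N$ be any connected semisimple $k$-group. For every $g\in G(\BA)$ there is $\gamma\in G(k)$ with
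$$g\gamma=ca,\qquad\|c_v\|_v\ll_v1,\quad a\in A^-.$$
If $0<\eta\leq1$ and $\|gy\|\geq\eta$ for all non-zero $y\in k^N$, then $\|a\|\ll\eta^{-N}$.
\end{lemma}
\begin{proof}
The first claim is the covering of $G(\BA)/G(k)$ by a Siegel set \cite{Godement}, since conjugation by $A^-$ keeps compact subsets of $P_0(\BA)$ bounded. Next take a basis $y_i$ of $k^N$ on which $A$ acts by characters $\chi_i$. Then $|\chi_i(a)|\asymp\|g\gamma y_i\|\geq\eta$. The second claim follows because $\prod_i\chi_i=1$.
\end{proof}

\subsection{The cascade}
Put $G_0:=G$. If $G_{j-1}$ has a root, let $\beta_j$ be the highest root of an irreducible component of its root system. Let $G_j$ be the centraliser of the coroot $\beta_j^\vee$ in $G_{j-1}$. The process ends with a group $G_\nu$ which is the centraliser of $A$, so that $G_\nu\subset P_0$. We put
$$\mu:=\beta_1^\vee+\dots+\beta_\nu^\vee.$$

Every positive root $\alpha\neq\beta_j$ of $G_{j-1}$ satisfies
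\begin{equation}\label{eq:pairing}
\langle\alpha,\beta_j^\vee\rangle\in\{0,1\}.
\end{equation}
This standard property of the highest root also holds for non-reduced systems. So $G_j$ is the Levi factor of a standard parabolic subgroup $Q_j=G_jU_j$ of $G_{j-1}$. Let $U_j^-$ be the opposite unipotent radical. The reflection in $\beta_j$ fixes the roots of $G_j$ and exchanges those of $U_j$ and $U_j^-$. By induction, $w_0$ acts as the product of these $\nu$ commuting reflections. In particular $w_0\mu=-\mu$.

By \cite[Th\'eor\`eme 7.2]{BT} there is a $k$-morphism $\varphi_j:\SL_2\to G_{j-1}$ which is $\beta_j^\vee$ on the diagonal torus and maps the two root groups into those of $\pm\beta_j$. For $i>j$, \eqref{eq:pairing} shows that $\pm\beta_j\pm\beta_i$ is not a root. Hence the images of the $\varphi_j$ commute.

\subsection{The degree $\delta(L)$}\label{se:delta}
\begin{proposition}\label{prop:delta}
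We have
$$\delta(L)=\langle\lambda,\mu\rangle=\ord_of=\max\{\ord_os:0\neq s\in H^0(X,L)\}.$$
\end{proposition}
\begin{proof}
Put $d:=\langle\lambda,\mu\rangle$. Let $\SL_2$ act through $\varphi_1\cdots\varphi_\nu$. Then $e$ is a highest weight vector of weight $d$, so the orbit of $o$ gives a map $\BP^1\to X$ of degree $d$ joining $o$ to $w_0o$. Its $U_0$-translates join $o$ to every point of the open cell. Hence $\delta(L)\leq d$, and $\ord_os\leq d$ for all $s\neq0$. Any curve joining $o$ to the open cell has degree at least $\ord_of$. So it remains to prove that $\ord_of=d$.

As $G/P_0\to X$ is smooth, we may assume $P=P_0$. Let $f^\natural$ be the leading form at $0$ of $Y\mapsto f(\exp(Y)e)$. It is a non-zero homogeneous polynomial on $\fg/\fp_0$, invariant under $U_0$, and
\begin{equation}\label{eq:leading}
f^\natural(\Ad(a)Y)=(w_0\lambda-\lambda)(a)f^\natural(Y)\qquad(a\in A).
\end{equation}

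Put $W:=\bigoplus_j\fg_{-\beta_j}$. We claim that $U_0W$ is Zariski dense in $\fg/\fp_0$. Grading by $\beta_1^\vee$ and writing $\fg_1:=\operatorname{Lie}G_1$, we have
$$\fg/\fp_0=\fg(-2)\oplus\fg(-1)\oplus\fg_1/(\fg_1\cap\fp_0),\qquad\fg(-2)=\fg_{-\beta_1}.$$
By the representation theory of $\SL_2$, the map $\operatorname{ad}Y:\fg(1)\to\fg(-1)$ is bijective for some $Y\in\fg(-2)$, hence for general $Y$. So the middle component of a general vector can be removed by an element of $\exp\fg(1)\subset U_0$. The group $U_0\cap G_1$ acts trivially on $\fg(-2)$. The claim follows by induction, applied to $G_1$.

Thus $f^\natural|_W\neq0$. Now $\mu(z)$ acts on $W$ by $z^{-2}$, while $(w_0\lambda-\lambda)(\mu(z))=z^{-2d}$. By \eqref{eq:leading}, $f^\natural$ has degree $d$.
\end{proof}

Since $\delta(L)$ is geometric, it may be computed from the cascade over $\overline k$. This gives the values in Remarks \ref{rmk:examples}.

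\begin{lemma}\label{le:avoid}
Fix a place $v$ and let $Z$ be an effective divisor. Every ball of radius $r_v\leq1$ in $X(k_v)$ contains a ball of radius $cr_v$ which is disjoint from $Z$, where $c>0$ depends only on $v$ and $\deg Z$.
\end{lemma}
\begin{proof}
Let $Y$ run over the unit ball in the Lie algebra of the unipotent radical opposite to $P$. Use the chart $Y\mapsto b_v\exp(tY)o$, where $|t|_v$ is a small multiple of $r_v$. It scales distances by $\asymp r_v$. In this chart $Z$ is cut out by a polynomial of bounded degree and norm $1$. These polynomials form a compact set, so each is zero-free on some ball of a fixed radius.
\end{proof}

\section{Constructing points in adelic balls}
Throughout this section $\ell>N$ is a fixed integer. Implied constants may depend on $\ell$, but exponents written $O(1)$ do not.

\subsection{Returns of unipotent orbits}
\begin{lemma}\label{le:return}
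Let $h\in\SL_N(\BA[T])$ satisfy $h(0)=1$, and suppose that $h$ and $h^{-1}$ have degree at most $N$. Put $M_v:=\max(\|h_v\|_v,\|h_v^{-1}\|_v)$ and $M:=\prod_vM_v$. Then there is an integer $1\leq i\leq\ell$ such that
$$\|h(i)y\|\gg M^{-2N^2/\ell}\qquad\text{for all non-zero }y\in k^N.$$
\end{lemma}
\begin{proof}
It suffices to show that, for any non-zero $y_1,\dots,y_\ell\in k^N$,
\begin{equation}\label{eq:product}
\prod_{i=1}^\ell\|h(i)y_i\|\gg M^{-2N^2}.
\end{equation}
Let $E\subset k[T]^N$ consist of the vectors of degree less than $\ell$. We use its monomial basis, ordered by degree. Define automorphisms of $E\otimes k_v$ by
$$\Phi_v(y):=h_vy\bmod T^\ell,\qquad\Psi_v(y):=h_vy\bmod\prod_{i=1}^\ell(T-i).$$
The inverse of $\Psi_v$ is defined in the same way from $h_v^{-1}$. So $\Phi_v$ and $\Psi_v^{-1}$ have entries $\ll_vM_v$.

The maps $\Phi_v$ and $\Psi_v$ agree on vectors of degree less than $\ell-N$. Hence $\Phi_v\Psi_v^{-1}=1+K_v$, where $K_v$ has rank at most $N^2$ and entries $\ll_vM_v^2$. Every minor of $1+K_v$ is a signed sum of boundedly many minors of $K_v$, the empty one included. Therefore
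\begin{equation}\label{eq:minors}
\|\Phi_v\omega\|_v\ll_vM_v^{2N^2}\|\Psi_v\omega\|_v\qquad\text{for all }\omega\in\textstyle\bigwedge^\ell E.
\end{equation}

Let $l_1,\dots,l_\ell$ be the Lagrange polynomials for the nodes $1,\dots,\ell$, and take
$$\omega:=l_1y_1\wedge\dots\wedge l_\ell y_\ell\neq0.$$
Since $\Psi_v(l_iy_i)=l_ih_v(i)y_i$, we have $\|\Psi_v\omega\|_v\ll_v\prod_i\|h_v(i)y_i\|_v$.

On the other hand, $\Phi_v$ is unipotent and triangular, because $h(0)=1$. So it does not change the lexicographically first non-zero coordinate of $\omega$. The product formula gives $\prod_v\|\Phi_v\omega\|_v\geq1$. Multiplying \eqref{eq:minors} over all $v$ now proves \eqref{eq:product}.
\end{proof}

\subsection{Moving into the open cell}
Fix an idele $t$ with $t_v=1$ outside $S$, with $|t_v|_v\leq1$ for all $v$, and with $|t_v|_v<1$ for finite $v\in S$. Put
$$\Theta:=|t|^{-1/\ell},\qquad\Theta_v:=\begin{cases}\Theta&\text{if }v\mid\infty,\\1&\text{otherwise.}\end{cases}$$
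The product of the $q_v$ with $v\in S$ is at most $|t|^{-1}$. So $C^{\#S}\ll\Theta$ for any fixed $C$.

We call $g\in G(\BA)$ \emph{moderate} if $\|g_v\|_v\ll_v\Theta_v^{O(1)}$ for all $v$, uniformly in $S$ and $t$. Products and inverses of moderate elements are moderate.

\begin{lemma}\label{le:cell}
Let $c\in G_{j-1}(\BA)$ be moderate. Then there is $\gamma\in G_{j-1}(k)$ such that $c\gamma=bmu$, where $u\in U_j(\BA)$, the elements $b\in G_{j-1}(\BA)$ and $m\in G_j(\BA)$ are moderate, and $b_v\in U_j^-(k_v)$ for all $v\in S$.
\end{lemma}
\begin{proof}
For $g\in G_{j-1}$, let $\Delta(g)$ be the determinant of the block of $\Ad(g)$ from $\operatorname{Lie}U_j$ to itself. Multiplication identifies $U_j^-\times G_j\times U_j$ with the open set $\Delta\neq0$. The inverse map is polynomial in $g$ and $1/\Delta(g)$. At $v\notin S$ we can use \eqref{eq:bv} for $G_{j-1}/Q_j$ instead. So it suffices to find a moderate $\gamma\in U_j^-(k)$ with
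\begin{equation}\label{eq:Delta}
|\Delta(c_v\gamma)|_v\gg_v\Theta_v^{-O(1)}\qquad(v\in S).
\end{equation}

The left translates of $\Delta$ span a finite-dimensional representation. Its elements all transform by one character under right translation by $Q_j$, so restriction to $U_j^-$ is injective on it. It follows that $Y\mapsto\Delta(c_v\exp Y)$ is a polynomial on $\operatorname{Lie}U_j^-$, of degree less than a fixed integer $d$, and of norm $\gg_v\Theta_v^{-O(1)}$. Substitute $Y(y)=(y,y^d,y^{d^2},\dots)$. This gives a polynomial $F_v(y)$ with the same coefficients and of degree at most a fixed $d'$.

Put $d'':=d'[k:\BQ]$. For each prime $p$ let $e_p$ be least with $p^{e_p}\geq2d''$, so that $e_p=1$ for large $p$. Let $v\in S$ lie above $p$. By Lagrange interpolation, the integers $y$ with
$$|F_v(y)|_v<|p|_v^{(e_p-1)d'}\|F_v\|_v$$
lie in at most $d'$ classes modulo $p^{e_p}$. We remove these classes, at most $d''$ for each $p$. By inclusion--exclusion, at least $2^{-\#S}R-(1+d'')^{\#S}$ integers in $[1,R]$ remain.

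Interpolation also shows that, with at most $d''$ exceptions, the integers in $[1,R]$ satisfy $|F_v(y)|_v\gg R^{-O(1)}\|F_v\|_v$ for all $v\mid\infty$. Hence some $y\leq R=C^{\#S}\ll\Theta$ meets all these conditions. Then $\gamma=\exp Y(y)$ is moderate and satisfies \eqref{eq:Delta}.
\end{proof}

\subsection{One step of the cascade}
\begin{proposition}\label{prop:step}
Let $m\in G_{j-1}(\BA)$ be moderate. Then there is $\gamma\in G_{j-1}(k)$ such that
$$m\gamma=\omega\,\beta_j^\vee(t)^{-1}\,m'\,u,$$
where $u\in U_j(\BA)$, the elements $\omega\in G_{j-1}(\BA)$ and $m'\in G_j(\BA)$ are moderate, and
\begin{equation}\label{eq:close}
\|\omega_v-1\|_v\ll_v\Theta_v^{O(1)}|t_v|_v\qquad(v\in S).
\end{equation}
If the constants may depend on $S$, then the proposition holds with $\Theta$ replaced by $1$.
\end{proposition}
\begin{proof}
Write $\beta=\beta_j$ and
$$u^+(z):=\varphi_j\begin{pmatrix}1&z\\0&1\end{pmatrix},\quad u^-(z):=\varphi_j\begin{pmatrix}1&0\\z&1\end{pmatrix},\quad w:=\varphi_j\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
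For $z\neq0$ we have
\begin{equation}\label{eq:SL2}
u^+(z)=u^-(1/z)\,\beta^\vee(z)\,u^+(-1/z)\,w^{-1}.
\end{equation}

Let $t'$ be the adele with $t'_v=t_v^{-1}$ for $v\in S$ and $t'_v=0$ otherwise. We apply Lemma \ref{le:return} to
$$h(T):=m^{-1}u^+(-Tt')m,$$
for which $M\ll|t|^{-O(1)}$. This gives $1\leq i\leq\ell$ with $\|h(i)y\|\gg\Theta^{-O(1)}$ for all non-zero $y\in k^N$. The element $h(i)$ lies in the derived group of $G_{j-1}$. By Lemma \ref{le:reduction} for that group, $h(i)\gamma'$ is moderate for some $\gamma'\in G_{j-1}(k)$. With $z:=it'$ we get
$$m\gamma'=u^+(z)\cdot mh(i)\gamma'.$$

For $v\in S$ we have $|1/z_v|_v\ll_v|t_v|_v\leq1$. So \eqref{eq:SL2} gives a moderate $c$ with
$$m_v\gamma'=\begin{cases}u^-(1/z_v)\beta^\vee(z_v)c_v&\text{if }v\in S,\\c_v&\text{if }v\notin S.\end{cases}$$
Write $c\gamma''=bm''u$ as in Lemma \ref{le:cell}, and put $\gamma:=\gamma'\gamma''$. For $v\notin S$ take $\omega_v=b_v$ and $m'_v=m''_v$. For $v\in S$ take
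$$\omega_v=u^-(1/z_v)\cdot\beta^\vee(z_v)b_v\beta^\vee(z_v)^{-1},\qquad m'_v=\beta^\vee(i)m''_v.$$
This gives the required factorisation. Since $b_v\in U_j^-(k_v)$, both factors of $\omega_v$ are polynomials in $1/z_v$ with constant term $1$, bounded degree and coefficients $\ll_v\Theta_v^{O(1)}$. This proves \eqref{eq:close}, and shows that $\omega$ is moderate.

Now let $S$ be fixed. Let $s=(s_p)$ run over the unit ball of $\prod_p\BQ_p$, where $p$ runs over the places of $\BQ$ below $S$. After restriction of scalars, $s\mapsto h(s)$ is a polynomial map of bounded degree into a special linear group, with $h(0)=1$. By \cite[Theorems 0.1 and 8.4]{KT}, the set of $s$ such that $\|h(s)y\|<\eta$ for some non-zero $y\in k^N$ has measure $O(\eta^\alpha)$. Here $\alpha>0$ and the implied constant depend only on $k$, $S$, $N$ and the degree.

Thus there is an $s$ with all $|s_p|_p\gg1$ and with $\|h(s)y\|\gg1$ for all non-zero $y$. We use it in place of $i$. The number $R$ in the proof of Lemma \ref{le:cell} is now bounded, so no power of $\Theta$ is lost.
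\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{le:avoid} at one archimedean place, we may assume that the ball is disjoint from $Z$. With the notation of \eqref{eq:bv}, put $g_v:=b_v^{-1}$ for $v\in S$ and $g_v:=1$ otherwise.

We apply Proposition \ref{prop:step} for $j=1,\dots,\nu$. The first input is $g$, and each later input is the element $m'$ from the previous step. For $i<j$, the group $G_{j-1}$ centralises $\beta_i^\vee$ and normalises $U_i$. So the factorisations combine to give
\begin{equation}\label{eq:final}
g\gamma=\omega\,\mu(t)^{-1}\,m\,u.
\end{equation}
Here $\gamma\in G(k)$ and $u\in U_0(\BA)$, the elements $\omega$ and $m\in G_\nu(\BA)$ are moderate, and $\omega$ satisfies \eqref{eq:close}.

Put $x:=\gamma o$. The last three factors in \eqref{eq:final} fix $o$, so $x=b_v\omega_vo$ for $v\in S$. Therefore
\begin{equation}\label{eq:dist}
d_v(x,\xi_v)\leq C_v\Theta_v^{O(1)}|t_v|_v\qquad(v\in S),
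\end{equation}
where $C_v=1$ for almost all $v$. For finite $v$ we may take $C_v\geq1$ to be a power of $q_v$. By \eqref{eq:height} and Proposition \ref{prop:delta},
\begin{equation}\label{eq:Hx}
H_L(x)\asymp\|g\gamma e\|=|t|^{-\langle\lambda,\mu\rangle}\|\omega me\|\ll\Theta^{O_L(1)}|t|^{-\delta(L)}.
\end{equation}

It remains to choose $t$. Let $\eps'>0$. Take $|t_v|_v=r_v/C_v$ for finite $v\in S$, and $|t_v|_v=c\,r^{\eps'}r_v$ for $v\mid\infty$. Then $|t|\asymp c^{d}r^{1+d\eps'}$, where $d$ is the number of archimedean places. If $\ell$ is large in terms of $\eps'$, the power of $\Theta$ in \eqref{eq:dist} is $\ll c^{-1/2}r^{-\eps'}$. So $x\in\CB$ once $c$ is a small enough constant.

Now \eqref{eq:Hx} gives $H_L(x)\ll r^{-\delta(L)-O_L(\eps')}$. The monoid of nef classes is finitely generated, and $\delta$ is additive and positive on the non-trivial generators. So one small $\eps'$ serves for all $L$. For fixed $S$ we take $\Theta=1$ and $\eps'=0$. \qed

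\subsection{Proof of Theorem \ref{thm:sharp}}
Apply Theorem \ref{thm:main} with $\eps=0$, imposing a condition at $v$ only. For every $\xi\in X(k_v)$ and every small $r>0$, it gives a point $x\in X(k)$ outside a prescribed divisor with $d_v(x,\xi)\leq r$ and $H_L(x)\ll r^{-\delta(L)}$. This proves both upper bounds.

For the lower bounds, let $x=\gamma o\in X(k)\setminus D$. By Proposition \ref{prop:delta} we have $|f(\gamma e)|_v\ll d_v(x,o)^{\delta(L)}\|\gamma e\|_v$. Since $f(\gamma e)\neq0$, the product formula gives
\begin{equation}\label{eq:liouville}
H_L(x)\,d_v(x,o)^{\delta(L)}\gg1.
\end{equation}
As $G(k)$ is transitive on $X(k)$, this completes (2).

By Lemma \ref{le:avoid}, the ball of radius $r$ about $o$ contains a ball of radius $\gg r$ disjoint from $D$. By \eqref{eq:liouville}, all its rational points have height $\gg r^{-\delta(L)}$. This completes (1). \qed

\section{Counting points on cominuscule varieties}\label{se:count}
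Let $X$ be cominuscule. We replace $G$ by its image in the automorphism group of $X$, which is adjoint and $k$-simple. We take $L=-K_X$ and give $V$ the norms $\|y\|_v:=\max_j|s_j(y)|_v$.

Let $\fn^-$ be the Lie algebra of the unipotent radical opposite to $P$. It is abelian, so the grading of $\fg$ attached to $P$ has three terms. Let $\eta$ be the corresponding cocharacter of $A$. Then
$$\Ad(\eta(z))|_{\fn^-}=z^{-1},\qquad\eta(z)e=z^ne.$$
Put $\fu:=\Ad(w_0)\fn^-\subset\operatorname{Lie}U_0$ and $\eta':=w_0\eta^{-1}w_0^{-1}$, so that $\eta'(z)$ acts on $\fu$ by $z$. The map $u\mapsto\exp(u)w_0o$ identifies $\fu$ with $X\setminus D$. We fix a basis of $\fu$ and normalise the measure on $\fu(\BA)$ so that $\fu(k)$ has covolume $1$.

Over $\overline k$, the variety $X$ is a product of Galois conjugate flag varieties of Picard rank one. So the components of $D_{\overline k}$ form a basis of $\Pic X_{\overline k}$ and are permuted transitively. Let $k'$ be the field of definition of one component. The $L$-function of $\Pic X_{\overline k}$ is then $\zeta_{k'}$.

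We fix a large finite set of rational primes, independent of $\CB$ and containing those ramified in $k'$. The places above them are called \emph{bad}, and the other finite places are called \emph{good}. We may assume that at good places all the data have good reduction and all constants in $\ll_v$ equal $1$.

\subsection{The local integrals}
Put $H_v(u):=\|\exp(u)e'\|_v$. Up to constants whose product is $1$, the measures $d\tau_v:=H_v(u)^{-1}du$ are the local Tamagawa measures. The first two terms of $\exp(u)e'$ show that
\begin{equation}\label{eq:Hlower}
H_v(u)\gg_v\max(1,\|u\|_v).
\end{equation}
For good $v$, we have $H_v(u)=1$ on $\fu(\fo_v)$, and each residue disc of $X(\fo_v)$ has measure $q_v^{-n}$.

\begin{lemma}\label{le:local}
For sufficiently small $\sigma_0>0$ the following hold.
\begin{enumerate}
\item We have $\int H_v^{-1+\sigma_0}du\ll1$, uniformly in $v$.
\item Let $v$ be good, and let $a_v$ be the number of places of $k'$ of degree one over $v$. For $\Re s\geq1-\sigma_0$,
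$$\int H_v^{-s}du=1+a_vq_v^{-1-\kappa(s-1)}+O(q_v^{-5/4}).$$
\item Let $\chi\neq0$ be a linear form on $\fu(k)$ whose coefficients have bounded denominators and conjugates of size $O(R)$. For all good $v$ not dividing a certain non-zero integer of size $O(R^{O(1)})$,
$$\int_{\chi(u)\in\fo_v}H_v^{-1+\sigma_0}du=1+O(q_v^{-3/2}).$$
\end{enumerate}
\end{lemma}
\begin{proof}
Cover $X$ by finitely many $G(k)$-translates of the open cell. For good $v$, the corresponding copies of $\fo_v^n$ cover $X(\fo_v)$. On each of them $H_v^{-1}$ is the absolute value of a polynomial of bounded degree with supremum $1$. The set where such a polynomial is at most $y$ has measure $O(y^c)$, with uniform constants and $c>0$ \cite[Lemma 2.4]{KT}. At each of the finitely many other places, small negative powers of polynomials are locally integrable. So $\int H_v^{4\sigma_0}d\tau_v\ll1$ for small $\sigma_0$. This gives (1). By H\"older's inequality it also gives
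\begin{equation}\label{eq:holder}
\tau_v(\Sigma)\ll q_v^{-2}\quad\Longrightarrow\quad\int_\Sigma H_v^{\sigma_0}d\tau_v\ll q_v^{-3/2}.
\end{equation}

Let $f_1$ be the section of $\CO(D)$ defining $D$. For good $v$ we have $H_v=\|f_1\|_v^{-\kappa}$. The locus $\|f_1\|_v=1$ has measure $1$. By the Lang--Weil estimate, the locus $\|f_1\|_v\leq q_v^{-1}$ has measure $a_v/q_v+O(q_v^{-3/2})$. The locus $\|f_1\|_v\leq q_v^{-2}$ has measure $O(q_v^{-2})$: it fills a proportion $1/q_v$ of the disc at a smooth point of $D$ modulo $v$, and there are $O(q_v^{n-2})$ singular points. Now (2) follows from \eqref{eq:holder}.

The polynomials $s/f_1$ on $\fu$, with $s\in H^0(X,\CO(D))$, form a space stable under scaling. They realise all $1$-jets at $0$, since $D$ is very ample. So they include the linear forms, and we can write $\chi=s_\chi/f_1$ with $s_\chi$ linear in $\chi$. If $s_\chi$ vanished on one component of $D_{\overline k}$, it would vanish on all of them by conjugation, and $\chi$ would be constant. So it vanishes on none.

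Evaluate $s_\chi$ at a suitable fixed finite set of algebraic points on each component. This shows that the same non-vanishing holds modulo $v$, unless $v$ divides a non-zero integer of size $O(R^{O(1)})$. For the remaining $v$, the non-integral $u$ with $\chi(u)\in\fo_v$ reduce into $f_1=s_\chi=0$. This locus has codimension two and bounded degree. So these $u$ have measure $O(q_v^{-2})$, and \eqref{eq:holder} gives (3).
\end{proof}

\subsection{Magnifying the ball}
Write $\CB=\prod_v\CB_v$, and fix a small constant $r_0>0$. If $v\in S$ is good or has $r_v\leq r_0$, choose $t_v$ with $|t_v|_v=r_v$ and put $g_v:=\eta(t_v)b_v^{-1}$. At all other places put $t_v:=1$ and $g_v:=1$. Then $|t|\asymp r$.

In the first case, each point of $\CB_v$ is represented by $y=b_v\exp(t_vY)e$ with $Y\in\fn^-(k_v)$ bounded, and
\begin{equation}\label{eq:zoom}
g_vy=t_v^n\exp(Y)e.
\end{equation}
This has the following consequences.
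\begin{enumerate}
\item[(a)] For $y$ in the cone above $\CB_v$ we have $\|g_vy\|_v\asymp|t_v|_v^n\|y\|_v$, with equality if $v$ is good.
\item[(b)] For good $v\in S$ we have $g_v\CB_v=\exp(\fn^-(\fo_v))o$.
\item[(c)] For bad $v$ there is an open subgroup $K_v\subset G(k_v)$, independent of $\CB$, such that $g_v^{-1}K_vg_v$ preserves $\CB_v$ and the norms of the vectors above it.
\end{enumerate}
For (c), an element close to $1$ moves $\exp(Y)e$ to a unit multiple of $\exp(Y')e$, with $Y'$ uniformly close to $Y$. The claim then follows from \eqref{eq:zoom} and the ultrametric inequality. When $g_v=1$ it holds because the radius is bounded below.

Write $g\gamma=ca$ as in Lemma \ref{le:reduction}, and put
$$Z:=\gamma D,\qquad J:=|(w_0\lambda)(a)|,\qquad B_1:=|t|^{-n}J.$$
Since $a\in A^-$, the operator $\Ad(a)$ on $\fu(k_\infty)$ has norm $O(1)$. Its modulus is $J^{-1}\leq1$.

\begin{lemma}\label{le:B1}
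We have $r^{-n}\ll B_1\ll r^{-\delta}$, where $\delta=\delta(-K_X)$.
\end{lemma}
\begin{proof}
The lower bound follows from $J\geq1$. A non-zero linear form supported on the part of $V$ of $\eta$-weight $n-i$ gives a homogeneous polynomial of degree $i$ on $\exp(Y)e$. So it vanishes to order $i$ at $o$, and $0\leq i\leq\delta$ by Proposition \ref{prop:delta}. Hence $g_v$ acts on $V$ with norm $\ll_v|t_v|_v^{n-\delta}$. Now
$$f\circ\gamma^{-1}=(w_0\lambda)(a)^{-1}f\circ c^{-1}g.$$
The left side is a non-zero rational linear form. So the product formula gives $1\ll J^{-1}|t|^{n-\delta}$.
\end{proof}

We parametrise $X\setminus Z$ by $x(u):=\gamma\exp(u)w_0o$, and put $y(u):=\gamma\exp(u)e'$. Then
$$g\,y(u)=(w_0\lambda)(a)\,c\exp(\Ad(a)u)e'.$$
Define
$$\CD_v:=\{u\in\fu(k_v):x(u)\in\CB_v\},\qquad h_v(u):=|t_v|_v^n\,|(w_0\lambda)(a)|_v^{-1}\,\|y(u)\|_v,$$
and $h:=\prod_vh_v$. Then $H(x(u))=B_1h(u)$. By (a),
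\begin{equation}\label{eq:hv}
h_v(u)\asymp H_v(\Ad(a)u)\qquad(u\in\CD_v),
\end{equation}
with equality for good $v$. (Recall that $a$ is trivial at the finite places.)

Put $Y:=B/B_1$ from now on, and $\CD:=\fu(\BA)\cap\prod_v\CD_v$. We have
$$\CN(B)=\#(\fu(k)\cap\CR(Y)),\qquad\CR(Y):=\{u\in\CD:h(u)\leq Y\}.$$
By \eqref{eq:Hlower} and \eqref{eq:hv}, the set $\CR(Y)$ is empty for $Y<c_0$, where $0<c_0\leq1$ is a constant. We put $B_0:=c_0B_1$.

\subsection{The volume}
\begin{proposition}\label{prop:volume}
For $Y\geq1$ we have
$$\vol\CR(Y)=\kappa^{-1}\tau(\CB)B+O\left(C^{\#S}JY^{1-\sigma_0/2}\right).$$
\end{proposition}
\begin{proof}
The function $F(s):=\int_\CD h^{-s}du$ is an Euler product. By \eqref{eq:hv} and Lemma \ref{le:local},
$$F(s)=\zeta_{k'}(1+\kappa(s-1))F_1(s),$$
where $F_1$ is holomorphic and $O(C^{\#S}J)$ for $1-\sigma_0\leq\Re s\leq2$. The factor $J$ comes from the substitution $u\mapsto\Ad(a)u$ at infinity. By the definition of $\tau$, the residue of $F$ at $s=1$ is $\varrho:=\kappa^{-1}B_1\tau(\CB)$. In particular $\varrho\ll C^{\#S}J$.

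For small $\sigma_0$, the convexity bound shows that the zeta factor is $O(|s|^{1/2})$ away from its pole. Shifting the contour gives
$$\int_0^Y\vol\CR(y)\,dy=\frac1{2\pi i}\int_{(2)}\frac{F(s)Y^{s+1}}{s(s+1)}\,ds=\frac{\varrho Y^2}{2}+O\left(C^{\#S}JY^{2-\sigma_0}\right).$$
The integrand on the left is non-decreasing. Taking differences with step $\frac12Y^{1-\sigma_0/2}$ on either side of $Y$ gives the result.
\end{proof}

\subsection{From the volume to the rational points}
We shall use the following elementary sieve.

\begin{lemma}\label{le:sieve}
Let $R,\rho\geq1$. Let $\Lambda\subset\BR^m$ be a lattice with successive minima at most $1/R$. Let $\Omega\subset\BR^m$ be semi-algebraic, of bounded complexity and of diameter $O(\rho)$. For each prime $p$ in a finite set $\mathscr P$, let $Z_p\subset\Lambda/p\Lambda$ lie in the zero set of a non-zero polynomial of bounded degree. Then the number of points of $\Lambda\cap\Omega$ which avoid every $Z_p$ is
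$$\frac1{\covol\Lambda}\left(\vol\Omega\prod_{p\in\mathscr P}\left(1-\frac{\#Z_p}{p^m}\right)+O\left(C^{\#\mathscr P}\rho^mR^{-1/3}\right)\right).$$
\end{lemma}
\begin{proof}
Let $d$ be a squarefree product of primes in $\mathscr P$. Let $N_d$ count the points of $\Lambda\cap\Omega$ lying in $Z_p$ for all $p\mid d$, and put
$$\theta_d:=\prod_{p\mid d}\frac{\#Z_p}{p^m}\leq\frac{C^{\#\mathscr P}}d.$$
By inclusion--exclusion it suffices to show that
\begin{equation}\label{eq:Nd}
N_d\covol\Lambda=\theta_d\vol\Omega+O\left(C^{\#\mathscr P}\rho^mR^{-1/3}\right).
\end{equation}
In the coordinates of a reduced basis of $\Lambda$, the set $\Omega$ lies in a box with sides $\gg R$ and volume $O(\rho^m/\covol\Lambda)$. For $d\leq R^{2/3}$, we obtain \eqref{eq:Nd} by applying Davenport's lemma \cite{Davenport} to each coset of $d\Lambda$.

For $d>R^{2/3}$ the main term is absorbed by the error, and we need only bound $N_d$. If $d$ has a divisor $d'\in[R^{1/3},R^{2/3}]$, we use $N_d\leq N_{d'}$. Otherwise $d$ has a prime factor $p>R^{1/3}$. Cover the box by cubes of side $\lceil R^{1/3}\rceil\leq p$. By the Schwartz--Zippel lemma, a proportion $O(R^{-1/3})$ of each cube lies in $Z_p$.
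\end{proof}

\begin{proposition}\label{prop:lattice}
There is $\sigma>0$ such that, for $Y\geq1$,
$$\#(\fu(k)\cap\CR(Y))=\vol\CR(Y)+O\left(C^{\#S}JY^{1-\sigma}\right).$$
\end{proposition}
\begin{proof}
We write $n':=n[k:\BQ]$. The subscripts $\mathrm f$ and $\infty$ denote finite and archimedean parts.

\emph{Step I: decomposition into orbits.} For a non-zero scalar $m$ and $z\in\fu$ we have
\begin{equation}\label{eq:affine}
\exp(mu+z)e'=m^n\exp(z)\eta'(m)\exp(u)e'.
\end{equation}
Let $v$ be bad. We have $\gamma=g_v^{-1}c_v$ with $c_v$ bounded. So (c) and \eqref{eq:affine} show that $\CD_v$ and $h_v|_{\CD_v}$ are invariant under $u\mapsto mu+z$, provided that
$$m\in E_v:=1+\fp_v^{e_v},\qquad z\in\Lambda_{0,v}:=\fp_v^{e_v}\fu(\fo_v),$$
with $e_v$ large but fixed. For good $v$ put $E_v:=\fo_v^\times$ and $\Lambda_{0,v}:=\fu(\fo_v)$. The corresponding maps preserve $H_v$. Let $\Lambda_0\subset\fu(k)$ be the lattice with completions $\Lambda_{0,v}$.

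These maps form a compact group, and its orbits $\CO=\prod_v\CO_v$ partition $\fu(\BA_{\mathrm f})$ into open sets. We consider only orbits that meet $\CD_{\mathrm f}$. On $\CO\cap\CD_{\mathrm f}$ the function $h_{\mathrm f}$ takes a constant value $h(\CO)$, and $H_{\mathrm f}\asymp h(\CO)$ on $\CO$. The part of $\CR(Y)$ above $\CO$ is
\begin{equation}\label{eq:piece}
\Omega_\CO\times(\CO\cap\CD_{\mathrm f}),\qquad\Omega_\CO:=\{u\in\CD_\infty:h_\infty(u)\leq Y/h(\CO)\}.
\end{equation}
It is empty unless $h(\CO)\ll Y$, which we now assume.

Choose $u\in\CO$. Let $\Lambda\supset\Lambda_0$ be the lattice in $\fu(k)$ with completions
$$\Lambda_v:=\begin{cases}\Lambda_{0,v}+\fp_v^{e_v}u_v&\text{if $v$ is bad},\\\Lambda_{0,v}+\fo_vu_v&\text{if $v$ is good}.\end{cases}$$
Let $S_\CO$ be the set of good $v$ at which $u_v$ is not integral. For $v\notin S_\CO$ we have $\CO_v=u_v+\Lambda_v$. For $v\in S_\CO$, the set $\CO_v$ is the complement in $\Lambda_v$ of a sublattice of index $q_v$. By \eqref{eq:Hlower} we have $\prod_{v\in S_\CO}q_v\ll Y$. Hence $C^{\#S_\CO}\ll_\eps Y^\eps$ and
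\begin{equation}\label{eq:covol}
\covol(\Ad(a)\Lambda)^{-1}\ll_\eps JY^\eps\vol\CO.
\end{equation}

\emph{Step II: the congruence conditions.} We claim that, for good $v\in S\cup S_\CO$, the set $\CO_v\cap\CD_v$ is defined in $\Lambda_v$ by the non-vanishing of a polynomial of bounded degree on $\Lambda_v/\fp_v\Lambda_v$. For $v\notin S$ a linear form does this.

Let $v\in S$, and let $y$ be a primitive multiple of $\exp(u_v)e'$. By (b) and \eqref{eq:affine}, the point $mu_v+z$ of $\CO_v$ lies in $\CD_v$ exactly when
$$f(w_0c_v\exp(z)\eta'(m)y)\in\fo_v^\times.$$
If $u_v$ is integral, we may take $u_v=0$ and $m=1$, and the claim follows. Otherwise multiply this expression by a fixed large power of $m$. We get an integral polynomial $F(m,z)$, divisible by $m$. The locus where $F$ is a unit is the full preimage of $\CO_v\cap\CD_v$ under the linear surjection
$$\fo_v\times\fu(\fo_v)\to\Lambda_v,\qquad(m,z)\mapsto mu_v+z.$$
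Composing $F$ with a linear section proves the claim.

These polynomials are non-zero because $\CO$ meets $\CD_{\mathrm f}$. Expand each in a basis of the residue field over $\mathbb F_p$, choose a non-zero coordinate, and multiply over the relevant $v\mid p$. We see that $\fu(k)\cap\CO\cap\CD_{\mathrm f}$ is obtained from a coset of $\Lambda$ by removing sets $Z_p$ as in Lemma \ref{le:sieve}, for the primes $p$ below $S\cup S_\CO$.

\emph{Step III: two crude bounds.} The lattice $\Ad(a)\Lambda$ contains $\Ad(a)\Lambda_0$, so it has a fundamental domain of bounded diameter. A bounded translation changes $H_\infty$ by a bounded factor. Also $\vol\{H_\infty\leq y\}\ll y^{1-\sigma_0}$ by Lemma \ref{le:local}(1). By \eqref{eq:hv} and \eqref{eq:covol}, the volume of \eqref{eq:piece} and the number of its rational points are both
\begin{equation}\label{eq:crude}
\ll_\eps JY^\eps\left(\frac Y{h(\CO)}\right)^{1-\sigma_0}\vol\CO.
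\end{equation}
Moreover $\int H_{\mathrm f}^{-1-\eps}du$ converges by Lemma \ref{le:local}. So for $0\leq\theta\leq1$,
\begin{equation}\label{eq:rankin}
\sum_{h(\CO)\leq y}h(\CO)^{-\theta}\vol\CO\ll_\eps y^{1-\theta+\eps}.
\end{equation}

\emph{Step IV: summation over the orbits.} Put $R:=Y^{\sigma_0/(2n'+4)}$ and $\rho:=R^{1/(6n')}$. By \eqref{eq:crude} and \eqref{eq:rankin}, the orbits with $Y/h(\CO)>\rho$ contribute
\begin{equation}\label{eq:E1}
O_\eps\left(JY^{1+\eps}\rho^{-\sigma_0}\right)
\end{equation}
to both the count and the volume. We may therefore assume that $Y/h(\CO)\leq\rho$.

Suppose that the last minimum of $\Ad(a)\Lambda$ exceeds $1/R$. By transference, the dual lattice has a non-zero vector of length $O(R)$. Composing it with $\Ad(a)$ gives a linear form of norm $O(R)$ which is integral on $\Lambda$. We write this form as $\operatorname{Tr}_{k/\BQ}\circ\chi$ with $\chi$ linear over $k$. Since $\Lambda\supset\Lambda_0$, there are $O(R^{n'})$ possible $\chi$, all with bounded denominators. For good $v$ we have $\chi(\CO_v)\subset\fo_v$.

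By Lemma \ref{le:local}(1) and (3), the orbits belonging to a given $\chi$ satisfy
$$\sum_\CO\vol\CO\ll Y^{1-\sigma_0}\prod_{v\text{ good}}\int_{\chi(u)\in\fo_v}H_v^{-1+\sigma_0}du\ll Y^{1-\sigma_0}R.$$
So by \eqref{eq:crude}, all orbits of this kind contribute
\begin{equation}\label{eq:E2}
\ll_\eps J\rho R^{n'+1}Y^{1-\sigma_0+\eps}\leq JY^{1-\sigma_0/2+\eps}
\end{equation}
to both the count and the volume.

For each remaining orbit we apply Lemma \ref{le:sieve} to $\Ad(a)\Lambda$ and a translate of $\Ad(a)\Omega_\CO$. This set is semi-algebraic of bounded complexity. By \eqref{eq:Hlower} and \eqref{eq:hv} it has diameter $O(\rho)$. The main term of the lemma is the volume of \eqref{eq:piece}. By \eqref{eq:covol} and \eqref{eq:rankin}, the errors sum to
\begin{equation}\label{eq:E3}
\ll_\eps C^{\#S}JY^{1+\eps}\rho^{n'}R^{-1/3}=C^{\#S}JY^{1+\eps}R^{-1/6}.
\end{equation}
For small $\eps$, each of \eqref{eq:E1}, \eqref{eq:E2} and \eqref{eq:E3} saves a fixed power of $Y$.
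\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}
The bounds for $B_0$ follow from Lemma \ref{le:B1}, and $\CN(B)=0$ for $B<B_0$ by construction. For $B\geq B_1$, Propositions \ref{prop:volume} and \ref{prop:lattice} give
$$\CN(B)=\kappa^{-1}\tau(\CB)B+O\left(C^{\#S}JY^{1-\sigma}\right)$$
for some $\sigma>0$. By monotonicity this also holds for $B_0\leq B<B_1$, since both $\CN(B)$ and the main term are then $O(C^{\#S}J)$.

Finally $JY=|t|^nB\asymp r^nB$. Each $\CB_v$ with $v\in S$ has measure $\gg r_v^n$, so $\tau(\CB)\gg C^{-\#S}r^n$. The error term therefore has the stated form, after enlarging $C$. \qed

\end{document}
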